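\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\def\Xint#1{\mathchoice
  {\XXint\displaystyle\textstyle{#1}}%
  {\XXint\textstyle\scriptstyle{#1}}%
  {\XXint\scriptstyle\scriptscriptstyle{#1}}%
  {\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
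\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}
    \vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\avgint{\Xint-}

\begin{document}

\title[Poincar\'e inequalities without doubling]{The Poincar\'e inequality is open ended without doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$ and let $w$ be any weight in $\R^n$ such that
\[
\inf_{c}\left(\int_Q|f-c|^p\,w\right)^{\frac1p}\le C\,\ell(Q)\left(\int_Q|\nabla f|^p\,w\right)^{\frac1p}
\]
for all cubes $Q$ and all Lipschitz functions $f$. We prove that the same inequality holds with a smaller exponent. For doubling weights this is the theorem of Keith and Zhong. Here nothing else is assumed about $w$, and the gain depends only on $n$, $p$ and $C$. The result holds for general measures on geometrically doubling metric spaces.

We also show that these weights are exactly those for which Haj\l asz's pointwise inequality, or the Lusin--Lipschitz approximation, holds, and we derive a Meyers estimate for the associated degenerate elliptic equations. The main step is a weak type estimate for a Calder\'on maximal function, in which the uniform convexity of $L^p$ takes the place of a covering lemma. Two examples show that the $(1,p)$ inequality is not open ended without doubling and that the estimates must depend on the dimension.
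\end{abstract}

\maketitle

\section{Introduction and Main Results}

Weighted Poincar\'e inequalities are at the base of the regularity theory of Fabes, Kenig and Serapioni \cite{FKS} for operators $\operatorname{div}(A\nabla u)$ whose ellipticity degenerates like an $A_2$ weight, and of its nonlinear counterpart \cite{HKM}. P\'erez and Rela \cite{PR} made these inequalities quantitative within the Muckenhoupt classes, and their estimates have since been sharpened in \cite{Claros,CPZ}. They also took up a broader problem, that of describing \emph{all} the weights for which the $(p,p)$ inequality holds, and they showed that membership in $A_\infty$ is not sufficient. This full class of weights is the subject of the present paper.

Throughout, a weight is a nonnegative locally integrable function, and cubes have sides parallel to the axes.

\begin{definition}\label{def:Pp}
Let $1\le p<\infty$. A weight $w$ in $\R^n$ belongs to $\cP_p$ if there is a constant $C$ such that
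\begin{equation}\label{eq:Pp}
\inf_{c\in\R}\left(\int_Q|f-c|^p\,w\,dx\right)^{\frac1p}\le C\,\ell(Q)\left(\int_Q|\nabla f|^p\,w\,dx\right)^{\frac1p}
\end{equation}
for every cube $Q$ and every Lipschitz function $f$. We write $[w]_{\cP_p}$ for the least such $C$.
\end{definition}

The class $\cP_p$ contains $A_p$. It also contains many weights which are not doubling. Examples are the log-concave weights \cite{FNT}, the monotone weights and Sawyer's one-sided $A_p^+$ weights on the line \cite{Saw}, and tensor products of these. A Poincar\'e--Sobolev inequality with a gain of integrability forces doubling \cite{AH}. So the self-improving methods of \cite{HK,PR}, which raise the exponent on the left, cannot be applied to the whole class.

For doubling weights there is a deeper kind of self-improvement, which lowers the exponent on the right. It is the analogue of the implication $A_p\Rightarrow A_{p-\varepsilon}$. We state it in its Euclidean form.

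\begin{theorem}[Keith and Zhong \cite{KZ}]\label{thm:KZ}
Let $1<p<\infty$ and let $w\in\cP_p$ be doubling. Then $w\in\cP_{p-\varepsilon}$ for some $\varepsilon>0$ depending on $n$, $p$, $[w]_{\cP_p}$ and the doubling constant of $w$.
\end{theorem}

Other proofs were given in \cite{EB1,KLVZ}, and a version for locally doubling measures is in \cite{BB2}. All of them use doubling to bound the oscillation of $f$ by a maximal function of $|\nabla f|^p$. The related result of \cite{PR} is obtained by extrapolation, and it assumes the inequality for every $A_p$ weight at once. To our knowledge, no result was available for a general weight in $\cP_p$.

\subsection{The \texorpdfstring{$(p,p)$}{(p,p)} Poincar\'e inequality for arbitrary weights}

We prove that the doubling hypothesis can be removed.

\begin{theorem}\label{thm:weights}
Let $1<p<\infty$ and $w\in\cP_p$. There is $\varepsilon\in(0,p-1)$, depending only on $n$, $p$ and $[w]_{\cP_p}$, such that $w\in\cP_q$ for every $q\in[p-\varepsilon,\infty)$. Moreover, $[w]_{\cP_q}$ is bounded in terms of $n$, $p$, $q$ and $[w]_{\cP_p}$.
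\end{theorem}

The proof also characterizes the class.

\begin{theorem}\label{thm:char}
Let $1<p<\infty$ and let $w$ be any weight. The following are equivalent.
\begin{enumerate}
\item $w\in\cP_p$.
\item $w\in\cP_q$ for some $1<q<p$.
\item There is $C$ such that for every cube $Q$ and every Lipschitz $f$ there is a Borel function $h:Q\to[0,\infty]$ with $\int_Qh^pw\le C\int_Q|\nabla f|^pw$ and
\[
|f(x)-f(y)|\le|x-y|\,\big(h(x)+h(y)\big),\qquad x,y\in Q.
\]
\item There is $C$ such that for every cube $Q$, every Lipschitz $f$ and every $\lambda>0$, the function $f$ is $\lambda$-Lipschitz on $Q\setminus E$ for some set $E$ with
\[
w(E)\le\frac{C}{\lambda^p}\int_Q|\nabla f|^p\,w\,dx .
\]
\end{enumerate}
\end{theorem}

Condition (3) is the pointwise inequality of Haj\l asz \cite{Haj}, and (4) is the Lusin--Lipschitz approximation. For doubling weights the equivalences follow from \cite{HK} and Theorem \ref{thm:KZ}. Outside the doubling setting, the closest result we know is that of Ambrosio, Bru\`e and Trevisan \cite{ABT}. They obtain such estimates for Gaussian measures and under lower bounds on the Ricci curvature, using the heat semigroup.

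\begin{remark}
Theorem \ref{thm:char} describes $\cP_p$ through properties of functions. We do not obtain a criterion in terms of averages of $w$ alone. The value of $\varepsilon$ given by our proof is effective but very small.
\end{remark}

\subsection{Poincar\'e inequalities in metric spaces}

The natural setting for the argument is a metric space $(X,d)$ which is \emph{geometrically doubling}: every ball can be covered by $N$ balls of half the radius. This is a bound on the dimension of $X$. It involves no measure, and it holds for every subset of $\R^n$. We let $\mu$ be any Borel measure with $0<\mu(B)<\infty$ for all balls $B$.

We write $g_f$ for a \emph{gradient} of the Lipschitz function $f$ in the sense of Definition \ref{def:grad}. The main examples are $|\nabla f|$ in weighted $\R^n$ and the minimal $p$-weak upper gradient in general. The hypothesis is that, for some $C_P$ and some $\sigma\ge1$,
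\begin{equation}\label{eq:PI}
\inf_{c\in\R}\int_B|f-c|^p\,d\mu\le C_P^p\,r(B)^p\int_{\sigma B}g_f^p\,d\mu
\end{equation}
for every ball $B$ and every Lipschitz function $f$. The following is our main result.

\begin{theorem}\label{thm:main}
Let $X$ and $\mu$ be as above, let $1<p<\infty$ and assume \eqref{eq:PI}. There are $\varepsilon\in(0,p-1)$, depending only on $N,p,C_P,\sigma$, and $\sigma'\ge 1$, depending only on $\sigma$, with the following property. For every $q\in[p-\varepsilon,\infty)$, every ball $B$ and every Lipschitz $f$ there is a Borel function $h:B\to[0,\infty]$ such that
\begin{equation}\label{eq:Haj}
\begin{gathered}
|f(x)-f(y)|\le d(x,y)\big(h(x)+h(y)\big),\qquad x,y\in B,\\
\int_Bh^q\,d\mu\le C\int_{\sigma'B}g_f^q\,d\mu .
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{eq:PIq}
\int_B|f-f_B|^q\,d\mu\le C\,r(B)^q\int_{\sigma'B}g_f^q\,d\mu .
\end{equation}
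Here $C$ depends only on $N,p,C_P,\sigma$ and on an upper bound for $q$.
\end{theorem}

\begin{remark}
A space carrying a doubling measure is geometrically doubling, and there the $(1,p)$ inequality implies \eqref{eq:PI} by \cite{HK}. So Theorem \ref{thm:main} contains the metric theorem of \cite{KZ}.

Completeness is not needed, because we only consider Lipschitz functions. If $X$ is complete, then \eqref{eq:PIq} passes to the Newtonian space $N^{1,q}(X)$. Indeed, by \cite{EB2} each of its elements is an $L^q$ limit of Lipschitz functions whose asymptotic Lipschitz constants converge in $L^q$ to its minimal $q$-weak upper gradient.
\end{remark}

Most of the work goes into the following endpoint estimate.

\begin{theorem}\label{thm:lusin}
Under the hypotheses of Theorem \ref{thm:main}, let $f$ be a Lipschitz function with bounded support and let $\lambda>0$. Then $f$ is $\lambda$-Lipschitz outside a Borel set $E$ with
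\[
\mu(E)\le\frac C{\lambda^p}\int_Xg_f^p\,d\mu,\qquad C=C(N,p,C_P,\sigma).
\]
\end{theorem}

For doubling measures this follows quickly from Vitali's lemma. In general, \eqref{eq:PI} controls the set where $f$ is steep at each single scale, but the same energy might be charged again at arbitrarily many scales.

We exclude this in two steps. A truncation argument shows that almost all the points where $f$ is very steep must be moderately steep in many separate ranges of scales. If there were too many such points, then smoothing $f$ between these ranges would produce a long bounded sequence whose initial and final segments have well separated convex hulls. By a lemma of James, there is no such sequence in $L^p$.

\subsection{Degenerate elliptic equations}

As an application we extend the higher integrability theorem of Meyers \cite{Mey} to every weight in $\cP_2$. Let $Q$ be a cube and let $A$ be a measurable real matrix with
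\[
A(x)\xi\cdot\xi\ge|\xi|^2,\qquad|A(x)\xi|\le\kappa|\xi| .
\]
Let $\mathcal G$ be the closure in $L^2(Q,w;\R^n)$ of the gradients of Lipschitz functions. For $F\in L^2(Q,w;\R^n)$, the Lax--Milgram lemma gives a unique $V\in\mathcal G$ such that
\begin{equation}\label{eq:pde}
\int_QAV\cdot\nabla\varphi\,w\,dx=\int_QF\cdot\nabla\varphi\,w\,dx\qquad\text{for all Lipschitz }\varphi .
\end{equation}
It is the gradient of the solution of the Neumann problem for $\operatorname{div}(wA\nabla u)=\operatorname{div}(wF)$.

\begin{corollary}\label{cor:meyers}
Let $w\in\cP_2$. There are $\varepsilon>0$ and $C$, depending only on $n$, $\kappa$ and $[w]_{\cP_2}$, such that
\[
\|V\|_{L^q(Q,w)}\le C\,\|F\|_{L^q(Q,w)},\qquad|q-2|\le\varepsilon .
\]
\end{corollary}

The usual proof through Gehring's lemma requires both doubling and a Poincar\'e--Sobolev inequality, and neither is available here.

\subsection{Failure for \texorpdfstring{$(1,p)$}{(1,p)} inequalities and in high dimensions}

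For doubling measures it makes no difference which exponent is put on the left hand side. In general it does. The constant $N$ cannot be dispensed with either.

\begin{proposition}\label{pro:examples}
Let $1<p<\infty$.
\begin{enumerate}
\item There is a measure on $[0,1]$ such that
\begin{equation}\label{eq:1p}
\avgint_B|f-f_B|\,d\mu\le C\,r(B)\left(\avgint_Bg_f^q\,d\mu\right)^{\frac1q}
\end{equation}
holds for $q=p$ and fails, for $B=[0,1]$, whenever $1\le q<p$.
\item There are compact spaces $X_m$ of diameter $3$ satisfying \eqref{eq:PI} with $\sigma=3$ and with $C_P$ independent of $m$, such that for each $1\le q<p$ the best constant in \eqref{eq:PIq} for $B=X_m$ tends to infinity with $m$.
\end{enumerate}
\end{proposition}

\subsection{Outline}
Section \ref{sec:prelim} fixes the notation and records two known lemmas, whose short proofs are in the appendix. Theorem \ref{thm:lusin} is proved in Section \ref{sec:lusin} and Theorem \ref{thm:main} in Section \ref{sec:KZ}. In Section \ref{sec:weights} we return to $\R^n$ and derive Theorems \ref{thm:weights} and \ref{thm:char} and Corollary \ref{cor:meyers}. The examples are in Section \ref{sec:examples}.

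\section{Preliminaries and two known lemmas}\label{sec:prelim}

Balls are open and come with a center and a radius $r(B)$. We write $aB$ for the concentric ball of radius $a\,r(B)$, and $f_B=\avgint_Bf\,d\mu$ for the average. A set is $r$-separated if its points are at mutual distance at least $r$. Geometric doubling is used only in the following form: an $r$-separated subset of a ball of radius $ar$ has at most $C(N,a)$ points.

We denote by $\Lip(f)$ the Lipschitz constant of $f$, and by $\Lip_b$ the space of Lipschitz functions on $X$ with bounded support. By McShane's theorem, a real Lipschitz function on a subset extends to $X$ with the same constant.

\begin{definition}\label{def:grad}
A \emph{gradient} assigns to every Lipschitz function $f$ a measurable function $g_f\ge0$, in such a way that the following hold $\mu$-almost everywhere.
\begin{itemize}
\item[(G1)] $g_{af+bu}\le|a|g_f+|b|g_u$ for $a,b\in\R$, and $g_{\eta f}\le|\eta|g_f+|f|g_\eta$ for $\eta\in\Lip_b$.
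\item[(G2)] $g_f(x)\le\lim_{r\to0}\Lip(f|_{B(x,r)})$.
\item[(G3)] $g_f=0$ on each level set $\{f=c\}$.
\item[(G4)] $g_{\phi\circ f}\le|\phi'(f)|\,g_f$ if $\phi:\R\to\R$ is Lipschitz and is $C^1$ outside a finite set, on which we put $\phi'=0$.
\end{itemize}
\end{definition}

For minimal $p$-weak upper gradients these are the standard calculus rules, see \cite[Chapter 2]{BB1}. They do not refer to an exponent, and we keep the same gradient when $p$ changes. By (G1) and (G3), $g_f=g_u$ almost everywhere on $\{f=u\}$.

From now until the end of Section \ref{sec:KZ} we assume \eqref{eq:PI} with $1<p<\infty$. Enlarging $\sigma$, we may suppose that it is a power of $2$. We call a constant \emph{structural} if it depends only on $N,C_P,\sigma$ and $p$, and can be chosen uniformly for $p$ in compact subsets of $(1,\infty)$. Unless otherwise stated, $C$ denotes a structural constant.

The first lemma is the basic step of Maz'ya's truncation method.

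\begin{lemma}\label{lem:trunc}
For every ball $B$, every Lipschitz function $u$ and all $a<b$,
\[
\min\big\{\mu(B\cap\{u\le a\}),\,\mu(B\cap\{u\ge b\})\big\}\le\left(\frac{2C_P\,r(B)}{b-a}\right)^p\int_{\sigma B\cap\{a<u<b\}}g_u^p\,d\mu .
\]
\end{lemma}

The second is a quantitative form, for $L^p$, of a criterion of James for superreflexivity \cite{James}.

\begin{lemma}\label{lem:james}
Let $s=\max\{p,p'\}$, $k\ge1$ and $J=2^k-1$. Let $\xi_0,\dots,\xi_J$ be elements of an $L^p$ space with norms at most $M$. Then there are $j\in\{1,\dots,J\}$, a convex combination $\xi$ of $\xi_0,\dots,\xi_{j-1}$ and a convex combination $\xi'$ of $\xi_j,\dots,\xi_J$ such that
\[
\|\xi'-\xi\|_p\le2M\,k^{-1/s}.
\]
\end{lemma}

\section{The proof of Theorem \ref{thm:lusin}}\label{sec:lusin}

For each $r\in2^{\Z}$ fix a maximal $r$-separated set $Z_r\subset X$ and let
\[
\cB_r=\{B(z,2r):z\in Z_r\}.
\]
For every $x$, the set $\{y:d(x,y)\le r\}$ lies in some member of $\cB_r$. For fixed $r$, the balls $\sigma B$ with $B\in\cB_r$ have overlap at most $C$. We work with a version of Calder\'on's maximal function \cite{Cal}. Put
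\[
D_Bf(x)=\avgint_B|f(y)-f(x)|\,d\mu(y),\qquad S_rf(x)=\frac1r\max_{x\in B\in\cB_r}D_Bf(x).
\]
Each $S_rf(x)$ is a seminorm in $f$, and
\begin{equation}\label{eq:twopoint}
|f(x)-f(y)|\le r\big(S_rf(x)+S_rf(y)\big)\qquad\text{if }d(x,y)\le r .
\end{equation}
For $B\in\cB_r$, Jensen's inequality and \eqref{eq:PI} give
\begin{equation}\label{eq:oneball}
\int_B(D_Bf)^p\,d\mu\le2^p\inf_c\int_B|f-c|^p\,d\mu\le Cr^p\int_{\sigma B}g_f^p\,d\mu .
\end{equation}
In particular $\|S_rf\|_p\le C\|g_f\|_p$ for each $r$. Our goal is a weak type bound for $\sup_rS_rf$.

We fix a finite range of scales and a small parameter,
\[
\cR=2^{\Z}\cap[r_0,R_0],\qquad\delta=\frac1{16\sigma},
\]
where $r_0\le R_0$ are powers of $2$. No constant will depend on $r_0$ or $R_0$. A \emph{scale function} is a $1$-Lipschitz function $\rho$ on $X$ with $0<\inf\rho\le\sup\rho<\infty$.

\subsection{Smoothing at a variable scale}

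The first lemma splits $f$ into a part which is regular below the scale $\rho$ and a part which is harmless above it.

\begin{lemma}\label{lem:smooth}
For every scale function $\rho$ there are linear operators $P_\rho:\Lip_b\to\Lip_b$ and $T_\rho:\Lip_b\to L^p(X\times\mathbb N)$ such that
\begin{gather}
\|T_\rho f\|_p\le C\|g_f\|_p,\qquad\|g_{P_\rho f}\|_p\le C\|T_\rho f\|_p,\label{eq:sm1}\\
\Big\|\sup_{r\le\delta\rho}S_r(P_\rho f)\Big\|_p+\Big\|\sup_{r\ge\rho}S_r(f-P_\rho f)\Big\|_p\le C\|T_\rho f\|_p .\label{eq:sm2}
\end{gather}
At the point $x$, the suprema are over the $r\in2^\Z$ with $r\le\delta\rho(x)$ and $r\ge\rho(x)$, respectively.
\end{lemma}

\begin{proof}
Take a maximal family of points $x_i$ with $d(x_i,x_j)\ge\delta\min\{\rho(x_i),\rho(x_j)\}$ for $i\ne j$. Put $r_i=\delta\rho(x_i)$ and $W_i=B(x_i,r_i)$, so that the $W_i$ cover $X$. If $x\in8\sigma W_i$, then $d(x,x_i)<\rho(x_i)/2$ and hence $\frac23\rho(x)<\rho(x_i)<2\rho(x)$. Thus the points $x_i$ with $x\in8\sigma W_i$ form a $\frac23\delta\rho(x)$-separated subset of $B(x,\rho(x))$, and the balls $8\sigma W_i$ have bounded overlap.

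Let $\psi_i=\min\{1,(2-d(\cdot,x_i)/r_i)_+\}$ and $\varphi_i=\psi_i/\sum_j\psi_j$. Then $\varphi_i$ vanishes outside $2W_i$ and is $C/r_i$-Lipschitz. Define
\[
P_\rho f=\sum_if_{8W_i}\,\varphi_i,\qquad T_\rho f(x,i)=\frac{f(x)-f_{8W_i}}{r_i}\,\chi_{8W_i}(x).
\]
For $f\in\Lip_b$ only finitely many indices contribute, so $P_\rho f\in\Lip_b$. The first inequality in \eqref{eq:sm1} follows from \eqref{eq:PI} and the bounded overlap. The function $H(x)=\sum_i|T_\rho f(x,i)|$ satisfies $\|H\|_p\le C\|T_\rho f\|_p$, again by the bounded overlap.

Fix $x$ and let $U=B(x,4\delta\rho(x))$. If $2W_i$ meets $U$, then
\[
d(x,x_i)<2r_i+4\delta\rho(x)\le6r_i+4\delta\,d(x,x_i),
\]
and so $x\in8W_i$. Therefore
\[
P_\rho f(y)=f(x)-\sum_ir_i\,T_\rho f(x,i)\,\varphi_i(y),\qquad y\in U .
\]
It follows that $P_\rho f$ is $CH(x)$-Lipschitz on $U$ and that $|f-P_\rho f|(x)\le\rho(x)H(x)$. The first fact and (G2) complete the proof of \eqref{eq:sm1}. If $r\le\delta\rho(x)$, every ball of $\cB_r$ containing $x$ lies in $U$, so $S_r(P_\rho f)(x)\le CH(x)$.

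Finally, if $B\in\cB_r$ meets $\{\rho\le r\}$, then $\rho\le5r$ on $B$. The first inequality in \eqref{eq:oneball}, with $c=0$, gives
\[
\sum_{r\in2^\Z}\int_{\{\rho\le r\}}S_r(f-P_\rho f)^p\,d\mu\le C\sum_{r\in2^\Z}\int_{\{\rho\le5r\}}\Big(\frac\rho r\Big)^pH^p\,d\mu\le C\|H\|_p^p .\qedhere
\]
\end{proof}

\subsection{Stopping does not overshoot}

The next lemma says that if $f$ has slope at most $\lambda$ down to a stopping scale $\tau$, then a slope much larger than $\lambda$ is rare down to a regularized stopping scale. The regularization is the one of David and Semmes \cite{DS}. Put $K=9/\delta^2$.

\begin{lemma}\label{lem:jump}
Let $f\in\Lip_b$ and $\lambda>0$, and let $\rho$ be a scale function with $\delta\rho\le R_0$. Suppose that $\tau:X\to(0,\infty)$ satisfies
\begin{equation}\label{eq:stop}
S_rf(y)\le\lambda\qquad\text{whenever }r\in\cR\text{ and }\tau(y)<r\le\delta\rho(y).
\end{equation}
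Let $\rho'(x)=\inf_y\big(\tau(y)+d(x,y)\big)$. Then the set
\[
E=\big\{x:\ S_rf(x)>K\lambda\text{ for some }r\in\cR\text{ with }\delta\rho'(x)<r\le\delta\rho(x)\big\}
\]
satisfies $\mu(E)\le C\lambda^{-p}\|g_f\|_p^p$.
\end{lemma}

\begin{proof}
Write $E=E'\cup E''$, where $E'$ corresponds to the scales $r>\delta^4\rho(x)$ and $E''$ to the scales $r\le\delta^4\rho(x)$.

\emph{Step 1: the set $E'$.} Consider all $r$ and all $B\in\cB_r$ containing a point $x$ with $\delta^4\rho(x)<r\le\delta\rho(x)$. If $z\in\sigma B$, then $d(z,x)<4\sigma r\le\rho(x)/4$, so $r$ is comparable to $\rho(z)$. Hence these balls $\sigma B$, taken over all scales, have bounded overlap. Chebyshev's inequality and \eqref{eq:oneball} give the bound for $\mu(E')$.

\emph{Step 2: good balls.} Call $B\in\cB_R$, with $R\in\cR$, \emph{good} if it contains a point $y_B$ such that
\[
\tau(y_B)<R\le\delta^2\rho(y_B).
\]
Fix such a point and put $c_B=f(y_B)$ and $R_B=R$. By \eqref{eq:stop},
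\begin{equation}\label{eq:goodavg}
\avgint_B|f-c_B|\,d\mu\le\lambda R_B .
\end{equation}
We claim that if $B$ and $B'$ are good, $R_{B'}\le R_B$ and $\sigma B\cap\sigma B'\ne\emptyset$, then
\begin{equation}\label{eq:compat}
|c_B-c_{B'}|\le\lambda R_B/\delta .
\end{equation}
Indeed, let $\hat R=8\sigma R_B=R_B/(2\delta)$. Then $d(y_B,y_{B'})\le\hat R\le\delta\rho(y_B)/2$, and so $\rho(y_{B'})\ge\rho(y_B)/2$. Thus $\hat R\in\cR$, and $\tau<\hat R\le\delta\rho$ at both $y_B$ and $y_{B'}$. Now \eqref{eq:compat} follows from \eqref{eq:twopoint} and \eqref{eq:stop}.

\emph{Step 3: truncation.} Let $t\ge t_0:=2\lambda/\delta$, and for each good ball put
\[
U_B=\sigma B\cap\{tR_B<|f-c_B|<2tR_B\}.
\]
If $U_B$ meets $U_{B'}$ and $R_{B'}\le R_B$, then \eqref{eq:compat} gives $tR_B<2tR_{B'}+tR_B/2$, that is, $R_B<4R_{B'}$. So the sets $U_B$, taken over all scales, have bounded overlap.

By \eqref{eq:goodavg}, $|f-c_B|\le tR_B$ on at least half of $B$. Lemma \ref{lem:trunc}, applied to $u=|f-c_B|$, therefore yields
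\[
\sum_{B\text{ good}}\mu\big(B\cap\{|f-c_B|\ge2tR_B\}\big)\le\frac C{t^p}\sum_{B\text{ good}}\int_{U_B}g_f^p\,d\mu\le\frac C{t^p}\|g_f\|_p^p .
\]
Let $\phi_B=\big(|f-c_B|/R_B-2t_0\big)_+\chi_B$. Integrating over $t\ge t_0$, and using $p>1$, we get
\begin{equation}\label{eq:phi}
\sum_{B\text{ good}}\int\phi_B\,d\mu\le C\lambda^{1-p}\|g_f\|_p^p .
\end{equation}

\emph{Step 4: the set $E''$.} Let $x\in E''$. There are $r\in\cR$ with $\delta\rho'(x)<r\le\delta^4\rho(x)$ and $B_0\in\cB_r$ containing $x$ with $D_{B_0}f(x)>K\lambda r$. Put $R=r/\delta$, which belongs to $\cR$. Since $\rho'(x)<R$, there is $y$ with $\tau(y)+d(x,y)<R$. Since $R\le\delta^3\rho(x)$, we have $\rho(y)\ge\rho(x)/2$ and hence $R\le\delta^2\rho(y)$.

Choose $B\in\cB_R$ containing $B(x,R)$. It contains $y$, so it is good, and it contains $B_0$. Thus
\[
\frac{9\lambda}{\delta^2}<\frac{D_{B_0}f(x)}r\le\frac1\delta\Big(4t_0+\phi_B(x)+\avgint_{B_0}\phi_B\,d\mu\Big),
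\]
which implies $\phi_B(x)+\avgint_{B_0}\phi_B\,d\mu>\lambda$. For given $B$ and $B_0$, the points of $B_0$ with this property form a set of measure at most $\frac2\lambda\int_{B_0}\phi_B\,d\mu$. We sum first over the balls $B_0\in\cB_{\delta R_B}$, which have bounded overlap, and then over the good balls $B$. By \eqref{eq:phi} we obtain $\mu(E'')\le C\lambda^{-p}\|g_f\|_p^p$.
\end{proof}

\subsection{The weak type estimate}

We can now combine the two lemmas.

\begin{proof}[Proof of Theorem \ref{thm:lusin}]
Let $Mf=\max_{r\in\cR}S_rf$, and let $\Lambda$ be the least constant such that
\[
\lambda\,\mu(\{Mf>\lambda\})^{1/p}\le\Lambda\|g_f\|_p,\qquad f\in\Lip_b,\ \lambda>0 .
\]
It is finite, by \eqref{eq:oneball} and because $\cR$ is finite. We will show that $\Lambda\le C$.

\emph{Step 1: a uniformly convex substitute for the energy.} Let $P$ and $T$ be the operators of Lemma \ref{lem:smooth} for the constant scale function $r_0$. If $u\in\Lip_b$ and $\mu(G)<\infty$, Kolmogorov's inequality gives $\int_GM(Pu)\,d\mu\le p'\Lambda\|g_{Pu}\|_p\,\mu(G)^{1/p'}$. Also $\|M(u-Pu)\|_p\le C\|Tu\|_p$ by \eqref{eq:sm2}. Hence, by \eqref{eq:sm1},
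\begin{equation}\label{eq:kolm}
\int_GMu\,d\mu\le C(1+\Lambda)\,\|Tu\|_p\,\mu(G)^{1/p'} .
\end{equation}
The advantage of $\|Tu\|_p$ over $\|g_u\|_p$ is that $T$ is linear. Discrete gradients are used for a similar purpose in \cite{ACD}.

\emph{Step 2: repeated stopping.} Fix $f\in\Lip_b$ with $\|g_f\|_p=1$, a level $\lambda>0$ and an integer $k\ge1$. Put $J=2^k-1$ and $\rho_0\equiv R_0/\delta$. For $j=1,\dots,J$, let $\tau_j(x)$ be the largest $r\in\cR$ such that
\[
r\le\delta\rho_{j-1}(x)\qquad\text{and}\qquad S_rf(x)>\lambda .
\]
If there is none, let $\tau_j(x)=r_0/2$. Then put
\[
\rho_j(x)=\inf_y\big(\tau_j(y)+d(x,y)\big).
\]
This is a scale function, with $r_0/2\le\rho_j\le\tau_j\le R_0$. Lemma \ref{lem:jump} applies with $\rho=\rho_{j-1}$, $\tau=\tau_j$ and $\rho'=\rho_j$. Let $E_j$ be the corresponding set, so that $\mu(E_j)\le C\lambda^{-p}$. Let
\[
G=\{x:\tau_j(x)\in\cR\text{ for all }j=1,\dots,J\}.
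\]
It has finite measure, since it is contained in $\{Mf>\lambda\}$.

If $x\notin G$, then $\rho_j(x)=r_0/2$ for some $j\le J$. As $\delta\rho_0=R_0$, every $r\in\cR$ then satisfies $\delta\rho_i(x)<r\le\delta\rho_{i-1}(x)$ for some $1\le i\le J$. So $\{Mf>K\lambda\}\subset G\cup E_1\cup\dots\cup E_J$, and
\begin{equation}\label{eq:split}
\mu(\{Mf>K\lambda\})\le\mu(G)+C\,2^k\lambda^{-p}.
\end{equation}

\emph{Step 3: the measure of $G$.} Let $f_i=P_{\rho_i}f$ for $0\le i\le J$, and consider the seminorms
\[
\cN_j(u)=\int_GS_{\tau_j(x)}u(x)\,d\mu(x),\qquad1\le j\le J .
\]
By construction $\cN_j(f)\ge\lambda\mu(G)$. On $G$ we have $\rho_j\le\tau_j\le\delta\rho_{j-1}$ for every $j$. Hence, on $G$, $\tau_j\le\delta\rho_i$ when $i<j$ and $\tau_j\ge\rho_i$ when $i\ge j$. Lemma \ref{lem:smooth} and H\"older's inequality give
\begin{equation}\label{eq:triangular}
\cN_j(f_i)\le C\mu(G)^{1/p'}\quad(i<j),\qquad\cN_j(f-f_i)\le C\mu(G)^{1/p'}\quad(i\ge j).
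\end{equation}

By \eqref{eq:sm1}, $\|Tf_i\|_p\le C\|g_{f_i}\|_p\le C$. We apply Lemma \ref{lem:james} to $\xi_i=Tf_i$. It provides an index $j$, a convex combination $u$ of the $f_i$ with $i<j$, and a convex combination $v$ of the $f_i$ with $i\ge j$, such that $\|T(v-u)\|_p\le Ck^{-1/s}$. By \eqref{eq:triangular} and \eqref{eq:kolm},
\[
\lambda\mu(G)\le\cN_j(u)+\cN_j(v-u)+\cN_j(f-v)\le C\big(1+(1+\Lambda)k^{-1/s}\big)\mu(G)^{1/p'} .
\]

\emph{Step 4: absorption.} We insert the resulting bound for $\mu(G)$ in \eqref{eq:split} and take the supremum over $f$ and $\lambda$. This gives
\[
\Lambda\le C_1(1+\Lambda)\,k^{-1/s}+C_12^{k/p},
\]
where $C_1$ is structural and independent of $k$. Taking the least $k\ge(2C_1)^s$, we conclude that $\Lambda\le1+2C_12^{k/p}$.

This bound does not depend on $\cR$. Letting $r_0\to0$ and $R_0\to\infty$, we see that $f^\#=\sup_{r\in2^\Z}S_rf$ satisfies $\mu(\{f^\#>\lambda\})\le C\lambda^{-p}\|g_f\|_p^p$. By \eqref{eq:twopoint}, $|f(x)-f(y)|\le2d(x,y)(f^\#(x)+f^\#(y))$. The theorem follows with $E=\{f^\#>\lambda/4\}$.
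\end{proof}

\section{The Keith--Zhong theorem without doubling}\label{sec:KZ}

In this section we prove Theorem \ref{thm:main}. For a Lipschitz function $f$, a ball $B$ and $\lambda>0$, let
\[
m_f(B,\lambda)=\inf\big\{\mu(E):E\subset B\text{ Borel},\ f\text{ is $\lambda$-Lipschitz on }B\setminus E\big\}.
\]
This is nonincreasing in $\lambda$. Let $0\le\eta\le1$ be a $1/r(B)$-Lipschitz function equal to $1$ on $B$ and to $0$ outside $2B$. We apply Theorem \ref{thm:lusin} to $\eta(f-f_{2B})$ and estimate its gradient by (G1)--(G3) and \eqref{eq:PI}. The result is
\begin{equation}\label{eq:localLusin}
m_f(B,\lambda)\le\frac C{\lambda^p}\int_{2\sigma B}g_f^p\,d\mu .
\end{equation}

For fixed $f$ and $q\ge1$ we consider two functionals,
\[
O_q(B)=\frac1{r(B)^q}\inf_c\int_B|f-c|^q\,d\mu,\qquad I_q(B)=\int_0^\infty\lambda^{q-1}m_f(B,\lambda)\,d\lambda .
\]
Both are at most $\Lip(f)^q\mu(B)$. Constants which depend on $q$ will be uniform for $q$ in bounded subsets of $[1,\infty)$.

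\subsection{Chains and absorption}

We will need to absorb terms which live on a larger ball. Without doubling, neighboring balls need not have comparable measures. However, \eqref{eq:PI} provides chains along which the measure never drops much.

\begin{lemma}\label{lem:chain}
Let $B$ be a ball of radius $r$ and let $0<\gamma\le1$. Let $z_1,\dots,z_L$ be a maximal $\gamma r/2$-separated subset of $\sigma B$. Put $B_i=B(z_i,\gamma r)$ and $\mu_i=\mu(B\cap\frac12B_i)$, and number the points so that $\mu_1$ is the largest.

There is $c_0>0$, depending only on $\gamma$ and the structural constants, such that each $i$ with $\mu_i>0$ is joined to $1$ by a chain of distinct indices whose consecutive terms $j,j'$ satisfy $\mu(B_j\cap B_{j'})\ge c_0\mu_i$.
\end{lemma}

\begin{proof}
Note that $L\le C(N,\sigma,\gamma)$ and that the balls $\frac12B_j$ cover $\sigma B$. Let $\mathcal I$ consist of $i$ and the indices which can be reached from $i$ by such chains, and suppose that $1\notin\mathcal I$. The set
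\[
W=\bigcup_{j\in\mathcal I,\ j'\notin\mathcal I}B_j\cap B_{j'}
\]
has measure at most $L^2c_0\mu_i$. Let $u=\dist(\cdot,\bigcup_{j\in\mathcal I}\frac12B_j)$. Since $\{u<\gamma r/2\}\subset\bigcup_{j\in\mathcal I}B_j$, both $\sigma B\cap\{0<u<\gamma r/2\}$ and $\frac12B_1\cap\{u<\gamma r/2\}$ lie in $W$. Lemma \ref{lem:trunc} with $a=0$ and $b=\gamma r/2$ gives
\[
(1-L^2c_0)\mu_i\le(4C_P/\gamma)^pL^2c_0\,\mu_i,
\]
which is false if $c_0$ is small.
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $\Phi$ be $O_q$ or $I_q$, and let $a\ge1$. There is $\theta>0$, depending only on $a$, $q$ and the structural constants, with the following property. If $\nu$ is a Borel measure and
\[
\Phi(B)\le\theta\,\Phi(aB)+\nu(aB)\qquad\text{for all balls }B,
\]
then $\Phi(B)\le2\nu(2a\sigma B)$ for all balls $B$.
\end{lemma}

\begin{proof}
We first show that, in the notation of Lemma \ref{lem:chain},
\begin{equation}\label{eq:subadd}
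\Phi(B)\le C_{\gamma,q}\max_i\Phi(B_i).
\end{equation}

Suppose that $\Phi=O_q$. Let $b_i$ minimize $\int_{B_i}|f-b_i|^q\,d\mu$, and let $\Theta$ be the largest of these integrals. Consecutive terms of the chain of $i$ satisfy $c_0\mu_i|b_j-b_{j'}|^q\le2^q\Theta$. Hence $\mu_i|b_i-b_1|^q\le(2L)^q\Theta/c_0$, and
\[
\int_B|f-b_1|^q\,d\mu\le2^q\sum_i\big(\Theta+\mu_i|b_i-b_1|^q\big)\le C_{\gamma,q}\Theta .
\]

Suppose that $\Phi=I_q$. Let $f$ be $\lambda$-Lipschitz on each $B_i\setminus E_i$, and put $E=\bigcup_iE_i$. Let $\tilde E$ be the union of $E$ and of the sets $B\cap\frac12B_i$ for which $c_0\mu_i\le\mu(E)$. Then $\mu(\tilde E)\le(1+L/c_0)\mu(E)$. For each of the remaining indices $i$, every intersection $B_j\cap B_{j'}$ along its chain contains a point outside $E$.

Passing through these points, we find $|f(x)-f(y)|\le4L\gamma r\lambda$ for all $x,y\in B\setminus\tilde E$. If moreover $d(x,y)<\gamma r/2$, then $x$ and $y$ lie in a common set $B_i\setminus E_i$. So $f$ is $8L\lambda$-Lipschitz on $B\setminus\tilde E$, and
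\[
m_f(B,8L\lambda)\le(1+L/c_0)\sum_im_f(B_i,\lambda).
\]
Integration in $\lambda$ completes the proof of \eqref{eq:subadd}.

Now let $\gamma=1/(2a)$ and $\theta=1/(2C_{\gamma,q})$, and apply \eqref{eq:subadd} to $aB$. For every ball $B$ we obtain a ball $B'$ of half its radius, centered in $a\sigma B$, such that
\[
\Phi(B)\le\tfrac12\Phi(B')+\nu(aB).
\]
Fix $B_*=B(x_*,r_*)$ and consider the balls $B(x,r)$ with $d(x,x_*)+2a\sigma r\le2a\sigma r_*$. This family contains $B_*$ and is stable under $B\mapsto B'$, and its members satisfy $aB\subset2a\sigma B_*$. The supremum $\Sigma$ of $\Phi$ over the family is therefore finite, and $\Sigma\le\frac12\Sigma+\nu(2a\sigma B_*)$.
\end{proof}

As a first use of the lemma we raise the exponent. When $\sigma>1$ and $\mu$ is not doubling, this does not follow from H\"older's inequality alone.

\begin{lemma}\label{lem:up}
For every $q\ge p$, inequality \eqref{eq:PI} holds with exponent $q$, dilation $2\sigma^2$, and a constant which is bounded for bounded $q$.
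\end{lemma}

\begin{proof}
Let $r=r(B)$, let $c$ minimize $\int_{\sigma B}|f-c|^q\,d\mu$, and put $\phi(t)=|t-c|^{q/p}\operatorname{sgn}(t-c)$. This is a bijection of $\R$ with $|t-t'|^q\le2^q|\phi(t)-\phi(t')|^p$. We apply \eqref{eq:PI} and (G4) to $\phi\circ f$, after truncating $f$ at a height larger than $\sup_{\sigma B}|f|$. For every $\eta>0$ we get
\begin{align*}
O_q(B)&\le2^q\Big(\frac{qC_P}p\Big)^p\int_{\sigma B}\Big|\frac{f-c}r\Big|^{q-p}g_f^p\,d\mu\\
&\le2^q\Big(\frac{qC_P}p\Big)^p\Big(\eta\,\sigma^qO_q(\sigma B)+\eta^{1-\frac qp}\int_{\sigma B}g_f^q\,d\mu\Big).
\end{align*}
Choose $\eta$ small and apply Lemma \ref{lem:absorb} with $a=\sigma$.
\end{proof}

\subsection{Lowering the exponent}

We now average Lipschitz extensions taken at many levels. This idea is due to Keith and Zhong \cite{KZ}, see also \cite{KLVZ}. Once \eqref{eq:localLusin} is known, it needs no doubling.

\begin{proposition}\label{pro:down}
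There is a structural constant $k_0$ such that, for every integer $k\ge k_0$, the exponent $q=p-1/k$ is larger than $1$ and
\[
I_q(B)\le Ck\int_{4\sigma^2B}g_f^q\,d\mu
\]
for all balls $B$ and all Lipschitz functions $f$.
\end{proposition}

\begin{proof}
Let $k>1/(p-1)$, $B^*=2\sigma B$ and $\lambda>0$. For $k<j\le2k$, let $E_j\subset B^*$ be any Borel set such that $f$ is $2^j\lambda$-Lipschitz on $B^*\setminus E_j$. Let $u_j$ be a $2^j\lambda$-Lipschitz function on $X$ which equals $f$ there. Put
\[
u=\frac1k\sum_{j=k+1}^{2k}u_j .
\]
Then $u=f$ on $B^*\setminus\bigcup_jE_j$, and almost everywhere on $B^*$
\[
g_u\le\min\{g_f,4^k\lambda\}+\frac\lambda k\sum_j2^j\chi_{E_j}.
\]
The last sum is at most twice its largest term. Applying \eqref{eq:localLusin} to $u$, we find
\begin{align*}
m_f(B,\lambda)&\le\sum_j\mu(E_j)+m_u(B,\lambda)\\
&\le\sum_j\Big(1+\frac{C2^{jp}}{k^p}\Big)\mu(E_j)+\frac C{\lambda^p}\int_{B^*}\min\{g_f,4^k\lambda\}^p\,d\mu .
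\end{align*}
Taking infima, we may replace $\mu(E_j)$ by $m_f(B^*,2^j\lambda)$. We multiply by $\lambda^{q-1}$ and integrate, using
\[
\int_0^\infty\lambda^{q-1-p}\min\{g,4^k\lambda\}^p\,d\lambda=4^{k(p-q)}\Big(\frac1q+\frac1{p-q}\Big)g^q\le8k\,g^q .
\]
Since $\sum_{j>k}2^{-jq}\le2^{-k}$ and $2^{j(p-q)}\le4$ for $j\le2k$, we obtain
\[
I_q(B)\le\big(2^{-k}+Ck^{1-p}\big)I_q(B^*)+Ck\int_{B^*}g_f^q\,d\mu .
\]
For large $k$, Lemma \ref{lem:absorb} applies with $a=2\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p_1\ge p+1$. By Lemma \ref{lem:up}, the hypothesis \eqref{eq:PI} holds for all exponents in $[p,p_1]$, with dilation $2\sigma^2$ and a common constant. Hence Proposition \ref{pro:down} applies to all of them with one integer $k=k(p_1)$. With $\sigma'=16\sigma^4$ we get
\[
I_q(B)\le C(p_1)\int_{\sigma'B}g_f^q\,d\mu,\qquad p-\tfrac1k\le q\le p_1-\tfrac1k .
\]
Let $\varepsilon$ be the value of $1/k$ for $p_1=p+1$. Since $p_1$ is arbitrary, this covers every $q\ge p-\varepsilon$.

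For $j\in\Z$ choose $E_j\subset B$ such that $f$ is $2^j$-Lipschitz on $B\setminus E_j$ and $\mu(E_j)\le2m_f(B,2^j)$. If the infimum is zero, we take the upper limit of a sequence of admissible sets with summable measures. Let $h=\sup_j2^{j+1}\chi_{E_j}$.

If $x,y\in B$ and $|f(x)-f(y)|/d(x,y)$ belongs to $(2^j,2^{j+1}]$, then $x$ or $y$ lies in $E_j$. This gives the pointwise inequality in \eqref{eq:Haj}. Since $m_f$ is nonincreasing in $\lambda$,
\[
\int_Bh^q\,d\mu\le2\sum_j2^{(j+1)q}m_f(B,2^j)\le C_q\,I_q(B).
\]
Finally, averaging the pointwise inequality in $y$ gives $\int_B|f-f_B|^q\,d\mu\le(4r(B))^q\int_Bh^q\,d\mu$, which proves \eqref{eq:PIq}.
\end{proof}

\section{Weights in \texorpdfstring{$\R^n$}{Rn} and degenerate elliptic equations}\label{sec:weights}

To keep the same cube on both sides of the inequalities, we regard each cube as a metric space in its own right.

\begin{proof}[Proof of Theorem \ref{thm:weights}]
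Fix a closed cube $Q$ with $w(Q)>0$. Let $d\mu=w\chi_Q\,dx$, and let $X$ be the support of $\mu$ with the Euclidean distance. Put $g_f=|\nabla f|$, computed with any Lipschitz extension of $f$. Two extensions have the same gradient almost everywhere on $X$, and (G1)--(G4) hold. For (G2) one uses that almost every point of $X$ is a Lebesgue density point.

A ball $B(x,r)$ of $X$ lies in a subcube of $Q$ of side $\min\{2r,\ell(Q)\}$, whose points are at distance less than $3\sqrt n\,r$ from $x$. So \eqref{eq:PI} holds with $C_P=2[w]_{\cP_p}$ and $\sigma=3\sqrt n$.

We apply Theorem \ref{thm:main} to the ball $B=X$, of radius $2\sqrt n\,\ell(Q)$. Then \eqref{eq:PIq} is the required inequality. If we set $h=\infty$ on $Q\setminus X$, then \eqref{eq:Haj} also gives condition (3) of Theorem \ref{thm:char} for each exponent $q\ge p-\varepsilon$, with a constant which is bounded for bounded $q$.
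\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Theorem \ref{thm:weights} gives (1)$\Leftrightarrow$(2), and we have just seen that (1)$\Rightarrow$(3). For (3)$\Rightarrow$(4), take $E=\{h>\lambda/2\}$.

Assume (4). Subtracting a constant, we may suppose that $0$ is a median of $f$ on $Q$ with respect to $w$. We apply (4) to $\min\{(f-2^j)_+,2^j\}$ with $\lambda=2^{j-1}/\operatorname{diam}Q$. The set $E$ must contain $Q\cap\{f\le2^j\}$ or $Q\cap\{f\ge2^{j+1}\}$, and the second has the smaller measure. Thus
\[
2^{jp}\,w\big(Q\cap\{f\ge2^{j+1}\}\big)\le C\ell(Q)^p\int_{Q\cap\{2^j<f<2^{j+1}\}}|\nabla f|^p\,w\,dx .
\]
Summing over $j\in\Z$, and doing the same for $-f$, we get (1).
\end{proof}

For the Meyers estimate we follow the Lipschitz truncation argument of Lewis \cite{Lewis}.

\begin{proof}[Proof of Corollary \ref{cor:meyers}]
All integrals and norms are taken on $Q$ with respect to $w\,dx$. The case $q=2$ is clear. Let $q=2-\theta$ with $0<\theta\le1/2$ small, and suppose first that $V=\nabla u$ with $u$ Lipschitz.

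By the proof of Theorem \ref{thm:weights}, there is $h\ge|\nabla u|+|F|$ such that $|u(x)-u(y)|\le|x-y|(h(x)+h(y))$ and
\begin{equation}\label{eq:hbound}
\|h\|_q\le C_0\big(\|\nabla u\|_q+\|F\|_q\big),
\end{equation}
where $C_0$ does not depend on $\theta$. We test \eqref{eq:pde} with a $2\lambda$-Lipschitz function which equals $u$ on $\{h\le\lambda\}$. This gives
\[
\int_{\{h\le\lambda\}}|\nabla u|^2\le\int_{\{h\le\lambda\}}|F|\,h+2\kappa\lambda\int_{\{h>\lambda\}}h .
\]
Multiplying by $\theta\lambda^{-1-\theta}$ and integrating over $\lambda>0$, we get
\[
\int_{\{h>0\}}|\nabla u|^2h^{-\theta}\le\int|F|\,h^{q-1}+4\kappa\theta\int h^q .
\]
By H\"older's inequality,
\[
\|\nabla u\|_q^2\le\|h\|_q^\theta\int_{\{h>0\}}|\nabla u|^2h^{-\theta}\le\|F\|_q\|h\|_q+4\kappa\theta\|h\|_q^2 .
\]
If $16\kappa\theta C_0^2\le1$, this and \eqref{eq:hbound} yield $\|\nabla u\|_q\le C\|F\|_q$.

For general $V$, take Lipschitz functions $u_i$ with $\nabla u_i\to V$ in $L^2$. Then $\nabla u_i$ solves \eqref{eq:pde} with datum $F+A(\nabla u_i-V)$. These data tend to $F$ in $L^2$, hence in $L^q$, and the estimate passes to the limit.

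Finally, let $q>2$ be close to $2$. Given a bounded field $F^*$, let $V^*\in\mathcal G$ be the solution for the transposed matrix with datum $F^*$. Then
\[
\int V\cdot F^*=\int AV\cdot V^*=\int F\cdot V^*\le C\|F\|_q\|F^*\|_{q'},
\]
and the estimate follows by duality.
\end{proof}

\section{Two counterexamples}\label{sec:examples}

We use the following elementary fact. If $\omega$ is nondecreasing on an interval $I$ with right endpoint $b$, then $|f(x)-f(b)|^p\omega(x)\le|I|^{p-1}\int_I|f'|^p\omega$ for $x\in I$. Hence, for every monotone $\omega$,
\begin{equation}\label{eq:monotone}
\inf_c\int_I|f-c|^p\omega\,dx\le|I|^p\int_I|f'|^p\omega\,dx .
\end{equation}

\begin{proof}[Proof of Proposition \ref{pro:examples}]
(1) Let $\omega(x)=\big(x\log^2(e^2/x)\big)^{p-1}$, and let $\mu$ be the sum of $\omega\,dx$ and a unit mass at $0$. We take $g_f=|f'|$ on $(0,1]$ and $g_f(0)=0$. The function $\omega$ is increasing, $\omega\le4^{p-1}$, and $\int_0^1\omega^{1-p'}dx=1/2$.

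If $0\notin B$, then \eqref{eq:1p} with $q=p$ follows from \eqref{eq:monotone}. If $0\in B$, then $1\le\mu(B)\le1+4^{p-1}$, and H\"older's inequality gives
\[
\int_B|f-f(0)|\,d\mu\le\omega(B)\int_B|f'|\,dx\le2\cdot4^{p-1}r(B)\Big(\int_Bg_f^p\,d\mu\Big)^{1/p}.
\]
So \eqref{eq:1p} holds for $q=p$. For $q<p$, the functions $f_t=\min\{(x/t-1)_+,1\}$ satisfy $\int g_{f_t}^q\,d\mu\le t^{1-q}\omega(2t)\to0$ as $t\to0$. On the other hand, they converge in $L^1(\mu)$ to the nonconstant function $\chi_{(0,1]}$.

(2) Let $X_m=[-1,1]\times(\R/6\Z)^m$ with the maximum metric, and let $g_f=\sum_i|\partial_if|$. Define $t$ by $t^{p-1}=3^{-m}$. Let $d\mu=\omega(x_1)\,dx$, where $\omega=t^{p-1}$ on $(-t,t)$ and $\omega=1$ elsewhere. Note that $\int_{-1}^1\omega^{1-p'}\le4$. A ball of radius $r$ has the form $B=I\times D$, where $|I|\le2r$ and $D$ is a cube of side $\min\{2r,6\}$.

For the standard Gaussian measure $\gamma$ on $\R^m$ one has $\|f-\int f\,d\gamma\|_{L^p(\gamma)}\le c_p\|\nabla f\|_{L^p(\gamma)}$, with $c_p$ independent of $m$ \cite{Pis}. Lebesgue measure on the unit cube is a $1$-Lipschitz image of $\gamma$. So $D$ satisfies a $(p,p)$ inequality with constant $2c_pr$. Combining this with \eqref{eq:monotone} for the average of $f$ over $D$, we get
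\begin{equation}\label{eq:product}
\int_{I\times D}|f-f_{I\times D}|^p\,d\mu\le C_p\,r^p\int_{I\times D}g_f^p\,d\mu\qquad\text{if $\omega$ is monotone on }I .
\end{equation}

If $\omega$ is not monotone on $I$, then $r\ge t$. Write $3B=I^*\times D^*$, and let $c_\pm$ be the averages of $f$ on $3B\cap\{\pm x_1>0\}$. Inequality \eqref{eq:product} applies to each of these halves, with $3r$ in place of $r$. Both $c_+$ and $c_-$ are values on $I^*$ of the function $x_1\mapsto\avgint_{D^*}f(x_1,\cdot)$. H\"older's inequality therefore gives
\[
\mu(B)\,|c_+-c_-|^p\le2r\,\frac{|D|}{|D^*|}\,4^{p-1}\int_{3B}g_f^p\,d\mu .
\]
If $r\le1$, then $|D|/|D^*|=3^{-m}=t^{p-1}\le r^{p-1}$. If $r>1$, then $|D|/|D^*|\le1\le r^{p-1}$. This proves \eqref{eq:PI} with $\sigma=3$ and a constant depending only on $p$.

Finally, let $f=\max\{-1,\min\{x_1/t,1\}\}$ and $1\le q<p$. Then
\[
\inf_c\int_{X_m}|f-c|^q\,d\mu\ge(1-t)\,6^m,\qquad\int_{X_m}g_f^q\,d\mu=2t^{p-q}\,6^m .
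\]
Since $X_m$ is a ball of radius $4$, and $t\to0$ as $m\to\infty$, the proof is complete.
\end{proof}

\section{Appendix: truncation and uniform convexity}

\begin{proof}[Proof of Lemma \ref{lem:trunc}]
Let $v=\min\{\max\{u,a\},b\}$. By (G3) and (G4), $g_v\le g_u\chi_{\{a<u<b\}}$. For any constant $c$, we have $|v-c|\ge(b-a)/2$ on all of $\{u\le a\}$ or on all of $\{u\ge b\}$. It remains to apply \eqref{eq:PI} to $v$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:james}]
Clarkson's inequalities \cite{Clark} imply that, in $L^p$,
\[
\Big\|\frac{\xi+\xi'}2\Big\|_p^s+\Big\|\frac{\xi-\xi'}2\Big\|_p^s\le\frac{\|\xi\|_p^s+\|\xi'\|_p^s}2 .
\]
For a dyadic block $I$ of $\{0,\dots,2^k-1\}$, let $\xi_I$ be the average of the $\xi_i$ with $i\in I$. Let $a_l$ be the mean of $\|\xi_I\|_p^s$ over the blocks of length $2^l$. Let $\vartheta$ be the minimum of $\|\xi_{I_+}-\xi_{I_-}\|_p$ over all blocks of length at least $2$, where $I_-$ and $I_+$ are the left and right halves of $I$.

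Then $a_l+(\vartheta/2)^s\le a_{l-1}$ for $1\le l\le k$, and so $k(\vartheta/2)^s\le a_0\le M^s$. For a block attaining the minimum, take $\xi=\xi_{I_-}$, $\xi'=\xi_{I_+}$ and $j=\min I_+$.
\end{proof}

\end{document}
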